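# Embedding 2-complexes in 3-space is NP-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every 2-complex that embeds in 3-space has a certificate of this fact that can be checked in polynomial time. The problem is known to be NP-hard, so it is NP-complete.

## 1 Introduction

Readers who come from 3-manifold topology may prefer to start with Section 2.

The theorems of Kuratowski and Whitney say which graphs embed in the plane. Carmesin [C] proved analogues for simply connected 2-complexes in 3-space. His constraint minors [C, part III] carry the theory over to certain complexes obtained from these by identifying vertices or edges, and Turner [Tu] has gone further in this direction.

Our subject is arbitrary 2-complexes. For these, planar embeddings of the links determine only a neighbourhood of the complex, and the chambers can be glued to that neighbourhood in infinitely many ways. If one of the gluings gives 3-space, is there a short proof of this?

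**Theorem 1.1.** *The problem of deciding whether a finite simplicial complex of dimension at most three embeds in $\mathbb R^3$ lies in NP. Hence it is NP-complete, both for 2-complexes and for 3-complexes.*

Topological and piecewise linear embeddability agree here. Matoušek, Sedgwick, Tancer and Wagner [MSTW1] proved that the problem is decidable, extending work of Jaco and Sedgwick [JSe] on knot exteriors. Their bound on the running time exceeds an iterated exponential tower, and they asked whether the problem lies in NP. Hardness is due to de Mesmay, Rieck, Sedgwick and Tancer [MRST].

By Theorem 1.1, embeddability can be decided in polynomial space, and so in exponential time. The hardness proof in [MRST] uses 3-manifolds bounded by tori. Thus recognising link exteriors in $S^3$ is NP-complete as well.

## 2 A 3-manifold perspective

Our 3-manifolds are compact, oriented and piecewise linear. A triangulation is any gluing of tetrahedra along faces that gives the manifold. A manifold is *embeddable* if each of its components embeds in $S^3$. We write $\partial_+X$ for the union of the boundary components of $X$ of genus at least two. Each occurrence of 'poly' stands for a polynomial with absolute coefficients.

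**Theorem 2.1.** *Embeddability of triangulated 3-manifolds $X$ with $\partial_+X=\emptyset$ lies in NP.*

**Theorem 2.2.** *Let $X$ be an embeddable 3-manifold with $t$ tetrahedra. Its triangulation extends to a triangulation, with $\mathrm{poly}(t)$ tetrahedra, of an embeddable manifold $X'$ with $\partial_+X'=\emptyset$.*

*Proof that Theorems 2.1 and 2.2 imply Theorem 1.1.* An oriented regular neighbourhood $X$ of a complex is determined by the position of each vertex link in a small sphere around the vertex; compare [Ne]. It consists of one ball for each simplex, glued as these positions prescribe. The positions have combinatorial descriptions of polynomial size, from which $X$ can be triangulated in polynomial time.

The certificate consists of these descriptions, an extension $X'$ as in Theorem 2.2, and a certificate for $X'$ as in Theorem 2.1. The verifier also checks that no component of $X$ is closed. ∎

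As in [MSTW1], we simplify the boundary by attaching 2-handles along boundary curves of planar surfaces. There are linearly many rounds, so we cannot afford to multiply the size even by a constant in each. We arrange that the number of tetrahedra needed grows only additively. The triangulations of consecutive rounds are unrelated, and we bound the cost of gluing them together by a filling norm. This norm does not see Dehn fillings, which is why tori remain in Theorem 2.2. They are handled by counting lattice points.

We need some notation. Boundary spheres are filled with balls unless we say otherwise. Let $\beta(X)$ be the sum of $2g-1$ over the boundary components of $X$, where $g\ge1$ is the genus. A connected manifold is *reduced* if it is irreducible and its boundary is incompressible. Cutting $X$ along spheres and discs leaves reduced manifolds. Those with boundary are the *pieces* of $X$, and they are unique up to homeomorphism.

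For a set $\Gamma$ of disjoint curves in $\partial X$, we obtain $X[\Gamma]$ by attaching 2-handles along them. Dehn filling along slopes $s$ on some boundary tori is denoted $X(s)$. The *weight* of a curve or surface is its number of intersections with edges. For a surface, $\chi_-$ is the sum of $\max(0,-\chi)$ over its components.

Two triangulations of a surface $S$ with a common subdivision of size $m$ are the ends of a triangulation of $S\times I$ of size $O(m)$. In particular, a boundary component with $m$ triangles can be given a one-vertex triangulation by adding a collar of size $\mathrm{poly}(m)$.

## 3 Crushing planar surfaces

Here we find the planar surfaces, and show that cutting along one adds few tetrahedra. We use the following facts about a triangulation with $t$ tetrahedra.

- **(N1)** Add homogeneous linear equations of total bit size $B$ to the matching equations. Every nonnegative integral solution is a sum of fundamental ones, of weight at most $2^{\mathrm{poly}(t,B)}$. A reducible manifold has an essential normal sphere. An irreducible manifold with compressible boundary has a fundamental compressing disc [HLP, Ma].
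- **(N2)** In a reduced manifold, an essential (incompressible and $\partial$-incompressible) surface of least weight in its isotopy class can be made normal. Its normal summands are essential and are not spheres or discs [JT; Ma, Theorem 4.1.36].
- **(N3)** *Crushing* a normal sphere or disc deletes the tetrahedra that contain quadrilaterals and reglues the others. Topologically it cuts along the surface. It may then undo connected sums, cut along discs, fill boundary spheres, and delete components $B^3$, $S^3$, $\mathbb RP^3$, $L(3,1)$ or $S^2\times S^1$. All this happens near the tetrahedra met by the surface [JR, Bu].
- **(N4)** Suppose that all normal spheres and discs are vertex links. Then each component with boundary of positive genus is reduced, has no normal sphere, and has one vertex in each boundary component [JR, Proposition 5.15]. Call such a triangulation *efficient*. By repeated crushing, each piece of an embeddable manifold has an efficient triangulation with at most $t$ tetrahedra.

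A surface is *octagonal* if it is normal except for one octagon. A *planar system* $(P,\Delta)$ in a reduced manifold $X$ consists of:

- a connected planar surface $P$, normal or octagonal, whose boundary curves are essential in $\partial X$;
- a nonempty set $\Delta$ containing all these curves but at most one.

We call the remaining curve $\delta$, and assume that it is not parallel to a curve of $\Delta$. The system is *tight* if for each $\Gamma\subseteq\Delta$, either $X[\Gamma]$ is reduced or all curves of $\Delta$ are trivial in $\partial X[\Gamma]$.

**Lemma 3.1.** *Let $X$ be reduced with nonempty boundary, and let $\Gamma$ be a set of disjoint curves in $\partial X$. Call a curve a meridian if it bounds a disc in $X[\Gamma]\setminus\mathrm{int}\,X$.*

1. *If $X[\Gamma]$ is not reduced, there is a planar system in which $P$ is essential and $\Delta$ consists of meridians.*
2. *If $X[\Gamma]$ is not reduced or is $S^3$, there is a tight planar system in which $\Delta$ consists of meridians.*

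*Proof.* For (1), suppose first that some connected planar surface in $X$ has exactly one boundary curve that is not a meridian. Let $P$ be one with the fewest boundary curves. A compressing disc of $X[\Gamma]$ provides such a surface. So in the remaining case $X[\Gamma]$ is reducible, and we let $P$ have the fewest boundary curves among the planar surfaces that meridian discs cap off to essential spheres.

In both cases minimality shows that $P$ is incompressible and has no trivial boundary curve. As $X$ is reduced, $P$ is not a sphere or a disc. A $\partial$-compression that joins two boundary curves contradicts minimality directly.

Any other $\partial$-compression splits a boundary curve into two, and splits $P$ into two surfaces with fewer boundary curves. If two of the three curves involved are meridians, so is the third. In the first case, therefore, one of the new surfaces has exactly one non-meridian. In the second case both new curves are meridians, and one of the two new spheres is essential. Both outcomes contradict minimality.

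Now let $X[\Gamma]=S^3$. By Li [Li], $X$ contains a planar surface of one of three kinds:

- it is essential and has at most one non-meridian;
- it is nonseparating and has at most one non-meridian;
- it has only meridians, and is strongly irreducible and $\partial$-strongly irreducible.

The first kind can be normalised. The second has exactly one non-meridian, as spheres in $S^3$ separate, so the argument above applies. The third can be made almost normal [BDS]. If it has a tube, compress the tube and take a component with boundary. Thus a planar system exists.

Among the systems whose set $\Delta$ consists of meridians, choose one that maximises $\beta(X[\Delta])$. If $\Gamma'\subseteq\Delta$ and $X[\Gamma']$ is not reduced, then (1) gives a system with $\beta(X[\Delta'])\ge\beta(X[\Gamma'])\ge\beta(X[\Delta])$. Hence equality holds. A 2-handle along a nontrivial curve lowers $\beta$, so our system is tight. ∎

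By Fox's theorem [Fo], every connected embeddable $X$ has a set $\Gamma$ with $X[\Gamma]=S^3$. So every piece $A$ of an embeddable manifold has a tight planar system with $A[\Delta]$ embeddable.

A connected planar surface $P$ caps off to a sphere in $X[\partial P]$. Let $X_P$ be the result of cutting along this sphere. For a planar system, $X_P$ is $X[\Delta]$ cut along a sphere or a disc.

**Lemma 3.2.** *Let $X$ have $t$ tetrahedra and $b$ boundary triangles. Let $P$ be a connected planar surface, possibly a sphere, that is normal or octagonal. Some manifold with at most $t+\mathrm{poly}(b)$ tetrahedra arises from $X_P$ by undoing connected sums and deleting components $S^3$, $\mathbb RP^3$, $L(3,1)$ or $S^2\times S^1$. Boundary components missed by $P$ keep their triangulations, and the others have one vertex.*

*Proof.* First let $P$ be normal. Glue a tetrahedron onto each boundary triangle that contains all three arc types. Now in each boundary triangle one edge weight is the sum of the other two. Call the triangle a *switch* if all three weights are positive.

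While there is a switch, choose one whose heaviest edge has the greatest possible weight $w$. That edge is also a heaviest edge of the triangle on its other side. So the weights around the surrounding quadrilateral satisfy $w=w_1+w_2=w_3+w_4$, with $w_1,w_2>0$. Layer a tetrahedron on the edge. This flips it to an edge of weight $|w_1-w_4|<w$ and preserves the sum property.

The surface extends normally, and the new tetrahedron contains a quadrilateral unless $w_1=w_4$. The number of switches drops by two if $w_1=w_4$, and is unchanged otherwise. Thus the process ends, and only $O(b)$ of the new tetrahedra have no quadrilateral.

Now each class of normally parallel boundary curves runs once around its own annulus of triangles. Cone off one side of this annulus, unless that side is a single vertex, and attach the cone over the resulting disc. This attaches a 2-handle in which the curves bound parallel normal discs. Fill the boundary spheres, and add collars that give the required boundary triangulations and shield the boundary from the surface. These steps use $\mathrm{poly}(b)$ tetrahedra. Finally crush the normal sphere and apply (N3).

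An octagon is made normal by retriangulating its tetrahedron without changing the faces. Start with a collar of the boundary sphere of the tetrahedron. On its inner side, apply the layering and capping above to the octagonal curve and the four triangular curves, and fill the remaining spheres. This gives a ball of bounded size in which the five curves bound disjoint normal discs. ∎

By the last paragraph we may assume that $P$ is normal whenever a few extra tetrahedra do no harm.

## 4 Filling tori

This section contains the proof of Theorem 2.1. Its main step is the following lemma, which is needed again in Section 6.

**Lemma 4.1.** *Let $N$ be reduced, with $t$ tetrahedra and one vertex in each boundary component. Let $(P,\Delta)$ be a tight planar system such that $\Delta$ lies on tori $T_1,\dots,T_k$, with slopes $s$. Then there are slopes $s'$ on these tori, of weight at most $2^{\mathrm{poly}(t)}$, and a homeomorphism $h\colon N(s)\to N(s')$ that is the identity on the boundary components missed by $P$.*

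*On $\partial_+N$, the map $h$ is a product of at most $k$ powers of Dehn twists. Each twisting curve is joined to a boundary torus by an essential annulus in some reduced partial filling of $N$.*

We first record how short slopes are used.

**Lemma 4.2.** *Let $(P,\Delta)$ be a planar system such that $\Delta$ lies on one-vertex tori, with slopes of total bit size $B$. Then $P$ has a connected planar summand $F$, of weight at most $2^{\mathrm{poly}(t,B)}$, such that all boundary curves of $F$ but at most one are parallel to curves of $\Delta$, provided that $N[\Delta]$ is embeddable.*

*Proof.* Use only the disc types of $P$, and require the boundary on each of these tori to be a multiple of the given slope. On this linear system, $\chi$ plus the number of curves on these tori is a linear function. It is positive on $P$, and hence on a fundamental summand $F$. Capping off $F$ gives a sphere or a disc, since $N[\Delta]$ contains no projective plane. ∎

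**Lemma 4.3.** *Let $N$ be embeddable, with $t$ tetrahedra and with boundary consisting of one-vertex tori. There are slopes of weight at most $2^{\mathrm{poly}(t)}$ that fill every component of $N$ to $S^3$.*

*Proof that Lemma 4.1 implies Lemma 4.3.* If $N$ is reducible, apply Lemma 3.2 to an essential normal sphere and continue with the result. For a solid torus, the compressing slope is determined by integral linear algebra. So it has polynomial bit size, and so does some slope meeting it once.

Otherwise consider a reduced component with boundary. Take a tight planar system with $N(s)=N[\Delta]$ embeddable, and let $s'$ be given by Lemma 4.1. Continue with the manifold provided by Lemma 3.2 to obtain slopes on the tori missed by $P$. These slopes also serve for $N(s')$, as $h$ is the identity there. If $\delta$ exists, its torus bounds a solid torus summand of $N(s')$. We choose its slope as above, using only the homology of $N(s')$.

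If there are $r$ tori at the start, there are $O(r)$ steps, and each adds $\mathrm{poly}(r)$ tetrahedra. So all triangulations that occur have size $\mathrm{poly}(t)$. ∎

*Proof that Lemma 4.3 implies Theorem 2.1.* In this proof boundary spheres created by crushing are left unfilled until the end. Say that a manifold bounded by spheres and tori *passes* if its first homology is free, of rank equal to the number of tori. Embeddable manifolds pass. If a manifold passes, the operations in (N3) can only split it into connected summands and discard spheres, balls and solid tori. So it is embeddable if and only if the result is.

The certificate is a sequence of steps of the following kinds, applied to a current manifold $N$.

- (a) Give a normal sphere or disc. Check that $N$ passes, and crush.
- (b) Give a surface and curves $(F,\Delta)$ as in a planar system, with $\partial F$ on one-vertex tori. Check that $N[\Delta]$ passes, and apply Lemma 3.2.
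- (c) Discard a component without boundary tori, giving a certificate [Sc, Iv] that it fills to $S^3$.

If nothing is left at the end, the input is embeddable.

Surfaces are given by coordinates in binary, and their topology is checked in polynomial time [AHT]. In (b) we cannot list all the layered tetrahedra. But on a one-vertex torus the flips perform the subtractive Euclidean algorithm, and so they form polynomially many runs of equal steps. Crushing a layered tetrahedron identifies its two old boundary triangles with its two new ones. Crushing a run gives a power of one such identification, which is found by repeated squaring. Hence every step can be checked in polynomial time.

Now let $N$ be embeddable. If it has a normal sphere or disc that is not a vertex link, then by additivity of $\chi$ it has a fundamental one. So steps (a) and (c) of polynomial size make $N$ efficient. Choose slopes by Lemma 4.3, a planar system with these slopes by Lemma 3.1, and a summand $F$ by Lemma 4.2.

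We claim that $F$ is not a sphere or a disc. If it were a normal one, it would be a vertex link, and hence a component of $P$. An octagonal one is a barrier [JR, Section 3] and cuts off a ball. Normalising a copy of it outside that ball gives a normal sphere or disc that cuts off a ball containing $F$. This is a vertex link, whose ball cannot contain an octagon. This proves the claim.

Essential normal curves on a one-vertex torus miss an arc type, so $F$ has no trivial boundary curve. Thus $F$ provides a step (b) with an embeddable result. Each step (b) lowers the number $r$ of tori and adds $\mathrm{poly}(r)$ tetrahedra, and each step (a) removes a tetrahedron. So the certificate has polynomial size. ∎

*Proof of Lemma 4.1.* Assume that $P$ is normal. Let it have $n_j$ curves on $T_j$, where $n_1\ge\dots\ge n_k$. Form a branched surface from $P$ by identifying all discs of the same type, all arcs of the same type, and all points on the same edge. Let $W$ be a regular neighbourhood of its union with the $T_j$, and let $\partial_0W$ be the frontier of $W$. The pair $(W,\partial_0W)$ has a triangulation of size $O(t)$ in which the edges of the $T_j$ are paths of bounded length.

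The lines transverse to the branched surface define a local system $w$ of signs. The curves on $T_j$ are straight and parallel, so $w$ extends over $T_j$ and is trivial there. Call a properly embedded surface in $W$ *directed* if it misses $\partial_0W$ and is cooriented with coefficients in $w$. Then $P$ is directed, and its curves on each $T_j$ are coherently oriented.

We fill the tori in order, adjusting the later slopes as we go. Suppose that $s_1,\dots,s_{j-1}$ have been fixed. Let $N_j$, $W_j$ and $P_j$ be the results of filling and capping. The adjustments are made by homeomorphisms, so $N_j$ is reduced by tightness. Moreover $\chi_-(P_j)\le kn_j$. Put
$$V_j=H_1(W,\partial_0W;\mathbb R_w)/\langle s_1,\dots,s_{j-1}\rangle ,$$
and let $\Lambda_j\subset V_j$ be the image of the integral classes. Let $\|\xi\|$ be the least $\ell^1$-norm of a simplicial relative cycle representing $\xi\in V_j$.

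By duality, $\|\xi\|$ is the supremum of $y(\xi)/|y|_\infty$ over the integral relative cocycles $y$ that vanish on $s_1,\dots,s_{j-1}$. Such a cocycle is dual to a normal surface with $O(t|y|_\infty)$ discs. Cancel its trivial and its oppositely oriented boundary curves on the tori, and cap off. We obtain a directed surface $Q_y$ in $W_j$ with $\chi_-(Q_y)=O(t|y|_\infty)$, whose curves on $T_j$ are straight and coherently oriented.

A *free annulus* is an annulus in $W_j$ from an essential curve in $T_j$ to another component of $\partial N_j$. It can be directed, and twisting along it preserves $w$.

**Sublemma 4.4.** *Either $N_j=T^2\times I$, or $\|s_j\|\le\mathrm{poly}(t)$ after twisting $P_j$ some number of times along a free annulus.*

*Proof.* We count parallel arcs, in the manner of Gordon and Litherland [GL]. Let $Q,Q'$ be directed surfaces whose curves on $T_j$ are straight and coherent and have different slopes. All points of $Q\cap Q'\cap T_j$ have the same sign. So each begins an arc of $Q\cap Q'$ that ends on another component of $\partial N_j$. In $Q$ these arcs form at most $3\chi_-(Q)$ parallel classes, unless one of them lies on a component of $Q$ that is a free annulus.

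Suppose two of the arcs are parallel in both surfaces. Choose them so that no third lies in both rectangles between them. The other intersections of the rectangles are circles and inessential arcs, which we remove by exchanging discs. The rectangles then form a free annulus. Its end on $T_j$ consists of one segment of each slope, so it is essential and has a third slope.

*Case 1: there is no free annulus.* Applying the above to $P_j$ and $Q_y$ gives
$$n_j|y(s_j)|\le9\,\chi_-(P_j)\,\chi_-(Q_y).$$
Hence $\|s_j\|=O(kt)$.

*Case 2: free annuli exist, and all have the same slope $f$ on $T_j$.* All spanning arcs of an annulus are parallel. So intersecting a free annulus with $Q_y$ gives $|y(f)|\le3\chi_-(Q_y)$, and hence $\|f\|=O(t)$. Intersecting it with $P_j$ shows that $p=|s_j\cdot f|$ is at most $3k$.

If $p=0$ we are done. Otherwise take an edge $e$ of $T_j$ that is not parallel to $f$. Complete $f$ to a basis $f,g$ such that $e=ag+a'f$ with $0\le a'<a$. Then $\|g\|\le\|e\|+\|f\|=O(t)$. Write $\pm s_j=pg+p'f$. One twist changes $p'$ by $p$, so we can arrange $0\le p'<p$. Then $\|s_j\|=O(kt)$.

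*Case 3: two free annuli have different slopes.* After removing inessential intersections in $N_j$, they meet in spanning arcs. A neighbourhood of their union with $T_j$ has a frontier consisting of discs. As $N_j$ is reduced, it is $T^2\times I$. ∎

If $N_j=T^2\times I$, then $j=k$ by tightness, and we take an edge as the last slope. Otherwise we twist as in the sublemma and fix $s_j$. The composite of these homeomorphisms is $h$. It remains to bound the weight of $s_j$.

An element of $\Lambda_j$ of norm at most $r$ lifts to an element of $\Lambda_{j-1}$ of norm at most $r+\|s_{j-1}\|$. Hence it lifts to an element of $\Lambda_1$ of norm at most $r+\mathrm{poly}(t)$. A real cycle representing this lift differs from an integral one by the boundary of a 2-chain. Rounding that chain gives an integral representative of norm at most $r+\mathrm{poly}(t)$. Therefore
$$\text{at most }2^{\mathrm{poly}(t)}\text{ elements of }\Lambda_j\text{ have norm at most }\mathrm{poly}(t).\tag{$*$}$$

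Write $s_j=a_1e_1+a_2e_2$, where $e_1,e_2$ are edges of $T_j$. The class of $P_j$ vanishes on $H_1(T_j)$ only on multiples of $s_j$. So $H_1(T_j)\to\Lambda_j$ is injective or has kernel $\langle s_j\rangle$.

In the first case, the parallelogram spanned by $s_j$ and $e_1$ contains at least $|a_2|$ lattice points, all of polynomial norm. In the second case, $e_1=a_2\xi$ and $e_2=-a_1\xi$ for some nonzero $\xi\in\Lambda_j$. Either way $(*)$ bounds $|a_2|$, and likewise $|a_1|$, by $2^{\mathrm{poly}(t)}$. ∎

## 5 Measuring markings

In this section we introduce a distance between triangulations of a surface. It is a variant of the filling norm studied by Bertolotti and Frigerio [BF].

A $G$-set is *admissible* if its stabilisers are abelian. A *chain over $G$* is a real alternating chain on the simplices spanned by an admissible $G$-set, taken modulo $G$. Its $\ell^1$-norm is $|c|$. For a 2-cycle $z$, let $\mathrm{fill}_G(z)$ be the infimum of $|c|$ over all $c$ with $\partial c=z$, where the $G$-set may be enlarged. Put $d(z,z')=\mathrm{fill}_G(z-z')$. We use three remarks freely.

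- A homomorphism pushes chains forward without increasing norms.
- The *prism* on three pairs $(x_i,x_i')$ is the alternation of $\sum_i(-1)^i(x_0,\dots,x_i,x_i',\dots,x_2')$. It has norm at most 3. It vanishes if two pairs coincide, or if $x_i=x_i'$ for all $i$. Prisms show that moving the points of $z$ by an equivariant map moves $z$ a distance at most $3|z|$. The same holds for maps to finitely supported probability measures, extended multilinearly.
- If $G$ is abelian, coning from a fixed point gives $\mathrm{fill}_G(z)\le|z|$.

An oriented triangulated surface gives a cycle over its fundamental group, on the vertex set of its universal cover. Boundary circles are first coned off, so that the cone points have cyclic stabilisers. For disconnected spaces we add over components.

A *marking* of $X$ is a triangulation $\tau$ of $\partial_+X$. It is *$m$-good* if it has at most $m$ triangles and $\mathrm{fill}_{\pi_1X}(\tau)\le m$. A triangulation of $X$ with $t$ tetrahedra induces a $5t$-good marking, and this stays good after Dehn filling.

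The first lemma is a form of Gromov's amenability argument [Gr].

**Lemma 5.1.** *Let $G$ be a torsion-free Kleinian group. Let $\Omega$ be a $G$-set whose nontrivial stabilisers are distinct maximal abelian subgroups and include all those of rank two. For 2-cycles on $\Omega$, the filling norm can be computed using chains on $\Omega$.*

*Proof.* Let $\Omega'$ be $\Omega$ together with the remaining maximal abelian subgroups. Every admissible enlargement of $\Omega$ maps to $\Omega'$. So let $z=\partial c$ with $c$ on $\Omega'$.

Maximal abelian subgroups are malnormal. Hence in degrees at least two, chains on $\Omega$ and on $\Omega'$ compute the homology of $G$ relative to the stabilisers [BE]. The added subgroups are cyclic, so the inclusion is injective on $H_2$ and surjective on $H_3$. Thus $c$ is homologous to a chain $c_0$ on $\Omega$ with $\partial c_0=z$.

By Hahn–Banach, there is an invariant 2-cochain $\alpha$ on $\Omega$ whose coboundary has sup-norm at most 1, and for which $\alpha(z)$ is the filling norm on $\Omega$. Assign to each added point, equivariantly, a mean on $\Omega$ invariant under its stabiliser. Averaging extends the coboundary to a cocycle $\omega$ on $\Omega'$ of norm at most 1. Then $\alpha(z)=\omega(c_0)=\omega(c)\le|c|$. ∎

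Next we project chains along a tree; compare [B+]. Let $G$ act without inversions on a tree with abelian edge stabilisers. An abelian subgroup fixes a vertex or an end, so any admissible set can be *placed* equivariantly at vertices and ends. For a vertex $u$, let $q_u(x)=x$ if $x$ is placed at $u$. Otherwise let $q_u(x)$ be the first edge from $u$ towards $x$. Put $q=\sum_uq_u$.

A simplex of dimension at least two has nonzero image under at most one $q_u$, since $u$ must be the median of any three of its points. So for a cycle $z$ placed at vertices, $qz$ is a sum of cycles $z_u$ over the vertex groups $G_u$, one for each orbit, and
$$\sum_u\mathrm{fill}_{G_u}(z_u)\le\mathrm{fill}_G(z).\tag{1}$$
Changing the placement moves the $z_u$ by at most $3|z|$ in total. By (1), a marking stays $m$-good when we cut along spheres or incompressible tori.

**Lemma 5.2.** *If the ends of each edge of $z$ are placed at distance at most $L$, then $d(z,qz)=O(|z|\log(L+2))$.*

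*Proof.* Give the tree edges independent uniform labels. If the path from $x$ to $y$ has edges $e_1,\dots,e_\ell$, triangulate the polygon $x,e_1,\dots,e_\ell,y$ as follows. Join each $e_i$, on both sides, to the nearest term with a smaller label, where $x$ and $y$ count as smallest. Let $H(x,y)$ be the expectation of this 2-chain, oriented so that $\partial H=1-q$.

For a triangle $\sigma$, the chain $\sigma-q\sigma-H\partial\sigma$ is a cycle. Consider the $i$-th edge from the centre on a leg of the tripod of $\sigma$. Its two contributions cancel unless its label is the smallest of the first $i$, which has probability $1/i$. So the cycle has norm $O(\log(L+2))$. Cone it off and sum over $z$. The terms $H\partial\sigma$ cancel. ∎

For a system of disjoint curves on a surface we use the dual tree. We write $z_\Sigma$ for the projection of $z$ to a complementary component $\Sigma$.

**Lemma 5.3.** *Let $\tau$ be a triangulation of size $m$ of a closed surface, and let $\chi(\Sigma)<0$. Then $\tau_\Sigma$ is within $O(m)$ of a triangulation of $\Sigma$ of size $O(m)$. If $\tau$ and $\Sigma$ are lifted from a nonorientable quotient, so is this triangulation.*

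*Proof.* Subdivide $\tau$ to be simplicial, and make it geodesic in a hyperbolic metric [CV]. Make $\partial\Sigma$ geodesic too. Then $\tau$ cuts $\Sigma$ into $O(m)$ central regions of triangles, corner triangles and strips of rectangles. Regard each strip as one rectangle, and triangulate. Moving the boundary vertices to the cone points turns the result into $\tau_\Sigma$. All this can be done in the quotient. ∎

The next lemma adapts the Jørgensen–Thurston theorem [Th]. 'Atoroidal' means that every incompressible torus is boundary parallel.

**Lemma 5.4.** *Let $X$ be connected, irreducible and atoroidal, with a nonempty $m$-good marking $\tau$. Then $X$ is a Dehn filling of a manifold $N$ with a triangulation of size $\mathrm{poly}(m)$ that induces $\tau$.*

*Proof.* Subdivide $\tau$ to a flag triangulation without induced 4-cycles, of size $O(m)$ [Dr]. Regard the dual polygons as mirrors meeting at right angles. The conditions on $X$ and on the subdivision exclude essential spherical and Euclidean suborbifolds. By Thurston's hyperbolisation theorem [Ka], $X$ has a hyperbolic structure of finite volume in which the tori are cusps and the polygons are totally geodesic and meet at right angles.

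By Lemma 5.1, a geodesic subdivision of the polygons bounds a straight chain of norm $O(m)$. This chain covers $X$ with degree one. Thus $X$ has volume $O(m)$.

Suppose two nonadjacent polygons of the universal cover are at a small distance $\eta$. The two reflections compose to a translation of length at most $2\eta$. Its Margulis tube meets a mirror plane in a disc of area at least a constant times $1/\eta$. Modulo a group of order at most 8, this disc embeds in $\partial_+X$, which has area $O(m)$. Hence $1/\eta=O(m)$. So for some $\varepsilon=1/\mathrm{poly}(m)$, the $\varepsilon$-thin part misses $\partial_+X$.

Replace each cusp of that thin part, and each tube of radius at least 2, by the convex hull of a $\frac1{10}$-dense subset of its boundary. These hulls contain all points at depth at least 1, and can be chosen with $\mathrm{poly}(m)$ faces. Let $N$ be their complement. On $N$ the injectivity radius is at least a constant times $\varepsilon$.

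Take the Voronoi cells of a net at a small multiple of this scale, cut them along the planes of the faces that meet them, and subdivide. By the volume bound this gives $\mathrm{poly}(m)$ geodesic tetrahedra. A collar restores $\tau$. ∎

**Lemma 5.5.** *Let $F$ be a nonorientable surface with $\chi(F)<0$, and let $\Sigma$ be its orientation cover. Let $\tau$ triangulate $\Sigma$, with size and $\mathrm{fill}_{\pi_1F}(\tau)$ at most $m$. Then over $\pi_1\Sigma$, the cycle $\tau$ is within $\mathrm{poly}(m)$ of the lift of a triangulation of $F$ of size $\mathrm{poly}(m)$.*

*Proof.* If $F$ has boundary, double it, apply the closed case, and return by (1) and Lemma 5.3. So let $F$ be closed. Apply the previous proof to the twisted $I$-bundle $X$ over $F$, and take a pleated homotopy equivalence $F\to X$ [Th].

This map is 1-Lipschitz for a hyperbolic metric on $F$. So for some $\eta=1/\mathrm{poly}(m)$, it sends the $\eta$-thin part of $F$ into the removed tubes. Triangulate $F$ with $\mathrm{poly}(m)$ triangles, each lying in that thin part or having diameter at most $\eta$. Straighten the images of the small triangles. After subdivisions of polynomial size, the map is simplicial over $N$.

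In the double cover $\Sigma\times I$, the lifted surface is homologous to a boundary component. Modulo the tubes, their difference bounds a simplicial 3-chain. Its coefficients vanish near the other boundary component and jump by at most $\mathrm{poly}(m)$ across each face. So its norm is $\mathrm{poly}(m)$. Finally send all vertices in each lift of a tube to a single point, which has cyclic stabiliser. This kills all terms inside the tubes and gives the required filling. ∎

## 6 Closing off boundary of higher genus

Here we deduce Theorem 2.2 from two lemmas, whose proofs fill Sections 7 and 8.

**Lemma 6.1.** *Let $\tau$ be an $m$-good marking of a reduced manifold $X$.*

1. *For every $m$-good marking $\tau'$, there is a homeomorphism $h$ of $X$ with $d(\tau,h\tau')\le\mathrm{poly}(m)$.*
2. *If an essential annulus joins a curve $f\subset\partial_+X$ to a boundary torus, then every power of the Dehn twist along $f$ moves $\tau$ by at most $\mathrm{poly}(m)$.*

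**Lemma 6.2.** *Let $X$ have $t$ tetrahedra, and let $(P,\Delta)$ be a planar system with $X[\Delta]$ embeddable. Let $\gamma_1,\dots,\gamma_r$ represent the classes of normally parallel curves of $\Delta$, with larger classes first. Put $X_i=X[\gamma_1,\dots,\gamma_{i-1}]$. If $X_i$ is reduced and $\gamma_i$ is essential in $\partial_+X_i$, then some $\mathrm{poly}(t)$-good marking of $X_i$ contains $\gamma_i$ in its 1-skeleton.*

The bound in Lemma 6.2 does not deteriorate with $i$, and it does not depend on the weight of $P$.

Let $\mathrm{cost}(X,\tau)$ be the least number of tetrahedra in a manifold $Y$, glued to $X$ along $\tau$, such that $X\cup Y$ is embeddable and $\partial_+(X\cup Y)=\emptyset$. The following rules hold for markings of size at most $m$.

**(R1)** Cost is invariant under homeomorphisms and subadditive under connected sums. The cost of $X$ is at most that of any Dehn filling of $X$. These are immediate.

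**(R2)** If $d(\tau,\tau')\le m$, then $\mathrm{cost}(X,\tau)\le\mathrm{cost}(X,\tau')+\mathrm{poly}(m)$. Indeed, apply Lemma 5.4 to the components of $\partial_+X\times I$ and insert the result between $X$ and $Y$.

**(R3)** Let $\gamma$ lie in the 1-skeleton of $\tau$, or cross each edge at most once. Cutting along $\gamma$ and coning gives a marking $\tau/\gamma$ of $X[\gamma]$. Triangulating the 2-handle shows that
$$\mathrm{cost}(X,\tau)\le\mathrm{cost}(X[\gamma],\tau/\gamma)+\mathrm{poly}(m).$$
It also shows that $\tau/\gamma$ is $\mathrm{poly}(m)$-good if $\tau$ is $m$-good.

**(R4)** If moreover $X$ is embeddable and $\gamma$ bounds a disc $D$ in $X$, the same inequality holds with $X$ cut along $D$ in place of $X[\gamma]$.

To see this, first let $\gamma$ separate its boundary component. Then $D$ separates, because closed surfaces in $X$ do. So $X[\gamma]$ is the connected sum of the two sides. Otherwise choose a simple curve $\lambda$ of weight $O(m)$ that crosses $\gamma$ once, and apply (R3) to $\lambda$ in a subdivision. Its 2-handle cancels the 1-handle dual to $D$. The cancellation is the identity away from $D\cup\lambda$, so the two resulting markings have a common subdivision of polynomial size.

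**Lemma 6.3.** *Let $X$ be embeddable with an $m$-good marking $\tau$. Then the pieces $A$ of $X$ have $\mathrm{poly}(m)$-good markings $\tau_A$ such that*
$$\mathrm{cost}(X,\tau)\le\mathrm{poly}(m)+\sum_A\mathrm{cost}(A,\tau_A).$$

*Proof that Lemma 6.1 implies Lemma 6.3.* By (1) and (R1), assume that $X$ is irreducible. Cut it along a maximal family of disjoint nonparallel incompressible tori. By Lemma 5.4, the union of the parts that meet $\partial_+X$ is a filling $N(s)$, where $N$ has $\mathrm{poly}(m)$ tetrahedra. Make all boundary components of $N$ one-vertex.

We shall change $N(s)$ by homeomorphisms that fix the cutting tori, and by cutting along spheres and discs. These changes extend to $X$. They preserve its pieces, its embeddability and the incompressibility of the cutting tori. As long as $\partial_+$ is compressible in $N(s)$, we find a surface $F$ in the corresponding component of $N$ as follows.

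*Case 1: the component is reducible.* Let $F$ be an essential normal sphere.

*Case 2: it is irreducible with compressible boundary.* Let $F$ be a fundamental compressing disc.

*Case 3: it is reduced.* By Lemma 3.1 there is a tight planar system $(P,\Delta)$ whose slopes are among $s$. If $P$ misses $\partial_+N$, let $F=P$.

Otherwise use Lemma 4.1 to replace the slopes of $\Delta$ by slopes $s'$ of polynomial bit size. The marking is $\mathrm{poly}(m)$-good in every partial filling of $N$. So by Lemma 6.1(2), the homeomorphism $h$ moves it by at most $\mathrm{poly}(m)$. By (R2), we may keep the same marking after the replacement, at polynomial cost.

The filling along $s'$ has compressible boundary. Take an essential planar system for it by Lemma 3.1(1), of least weight in its isotopy class. Let $F$ be the summand given by Lemma 4.2. By (N2), $F$ is again the surface of a planar system.

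In all cases we now replace $N$ by the result of applying Lemma 3.2 to $F$. If $F$ misses $\partial_+N$, the marking is unchanged. The effect on $X$ is then to undo connected sums and discard spheres and solid tori, so (R1) applies.

Otherwise $F$ meets $\partial_+N$ in one curve $\delta$, of weight at most $2^{\mathrm{poly}(m)}$. Let $\tau_0$ and $\tau_1$ be the markings before and after the flips in Lemma 3.2. We claim that $d(\tau_0,\tau_1)\le\mathrm{poly}(m)$.

Work over the group of the surface punctured at its vertices, and use the tree dual to $\delta$. If a layered tetrahedron contains a quadrilateral, some lift of $\delta$ separates two of its vertices from the other two. So $q$ kills it. Hence $d(q\tau_0,q\tau_1)$ is at most the number of the other layered tetrahedra. Lemma 5.2 bounds $d(\tau_0,q\tau_0)$ and $d(\tau_1,q\tau_1)$, which proves the claim. By (R2) and (R4), this step costs $\mathrm{poly}(m)$.

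Each step lowers $\beta(N)$ or increases the number of components with boundary. The number of boundary triangles is always $O(\beta(N))$. So there are $\mathrm{poly}(m)$ steps, and $N$ has $\mathrm{poly}(m)$ tetrahedra throughout.

At the end $\partial_+$ is incompressible in $N(s)$, and hence in $X$. The prime summands that meet $\partial_+$ are pieces, and their markings are $\mathrm{poly}(m)$-good by (1). The other pieces have cost zero. ∎

*Proof that Lemmas 6.1 and 6.2 imply Theorem 2.2.* For a piece $A$, choose an efficient triangulation of least size. Let $c(A)$ be the cost of the induced marking. By (N4), Lemma 6.3, Lemma 6.1(1) and (R2), it suffices to bound $c(A)$ for the pieces of $X$.

Let $A$ be any embeddable piece, with $K$ tetrahedra. Choose a tight planar system with $A[\Delta]$ embeddable, and define $\gamma_i$ and $A_i$ as in Lemma 6.2. There are $O(K)$ classes. We pass from $A_i$ to $A_{i+1}$, carrying a $\mathrm{poly}(K)$-good marking.

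If $\gamma_i$ is trivial in $\partial A_i$ or lies on a torus, keep the marking. Otherwise $A_i$ is reduced, by tightness. Lemma 6.2 gives a $\mathrm{poly}(K)$-good marking containing $\gamma_i$. By Lemma 6.1(1), (R1) and (R2), changing to this marking costs $\mathrm{poly}(K)$. Then apply (R3). The bound on the new marking does not depend on the old one.

At the end apply Lemma 6.3 to $A[\Delta]$. Its pieces $A'$ are the pieces of $A_P$. By Lemma 3.2 and (N4), each has at most $K+\mathrm{poly}(\beta(A))$ tetrahedra. Using Lemma 6.1(1) once more, we get
$$c(A)\le\mathrm{poly}(K)+\sum_{A'}c(A'),\qquad\text{where}\quad\sum_{A'}\beta(A')<\beta(A).$$
Starting from the pieces of $X$, this recursion meets at most $\beta(X)=O(t)$ manifolds. Each has at most $t+\beta(X)\,\mathrm{poly}(\beta(X))$ tetrahedra. So the total cost is $\mathrm{poly}(t)$. ∎

## 7 Comparing markings

Our goal in this section is Lemma 6.1. We project a filling of a marking to every boundary plane and add the results. This device is dual to the extension of quasi-cocycles by Frigerio, Pozzetti and Sisto [FPS]. We need polynomial constants, and we must allow annuli.

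Let $X$ be reduced. Cut it along a maximal family of incompressible tori, and consider the parts that meet $\partial_+X$. In each of them take the frontier annuli of the characteristic submanifold [JSh, Jo]. Their boundary curves are the *characteristic curves*. By hyperbolisation [Ka], the annuli cut the parts into *blocks* of three kinds:

- solid tori and thickened tori;
- $I$-bundles over surfaces with $\chi<0$, which meet $\partial_+X$ in their horizontal boundary;
- hyperbolic manifolds with totally geodesic boundary, in which the annuli and tori are cusps.

The characteristic curves cut $\partial_+X$ into surfaces $\Sigma$. Let $g$ be the total genus of $\partial_+X$. For $\Sigma$ in a hyperbolic block, triangulate the thick part of $\Sigma$ by $O(g)$ triangles of uniformly bounded geometry. Let $K_\Sigma$ be the complex obtained by replacing each thin component by a cone on its boundary. Putting annuli in place of the cones for collars of closed geodesics gives a triangulation of $\Sigma$, of size $O(g)$ and within $O(g)$ of $K_\Sigma$. Fix it.

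A marking is *standard* if it contains the characteristic curves, and outside collars of these curves it is the fixed triangulation in hyperbolic blocks and is lifted from the base in $I$-bundles. Standard markings of size $O(g)$ exist. A standard marking of size $m$ is within $O(m)$ of the sum of the coned triangulations of the $\Sigma$.

**Lemma 7.1.** *Let $z$ be a cycle on $\partial_+X$, with trivial stabilisers, that is homologous to a marking. Let $g$, $|z|$ and $\mathrm{fill}_{\pi_1X}(z)$ be at most $m$.*

1. *Standard markings of size $O(g)$ are $\mathrm{poly}(m)$-good.*
2. *If $z$ is a marking, it is within $\mathrm{poly}(m)$ of a standard marking of size $\mathrm{poly}(m)$.*

*Proof that Lemma 7.1 implies Lemma 6.1.* We may assume that $\tau$ and $\tau'$ are standard. In the base of each $I$-bundle, each of the two triangulations gives a system of disjoint arcs, of polynomial weight, that cuts the base into a disc. If the base is closed, we first remove a disc from it.

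By [MSTW2], two systems of $n$ disjoint arcs on any compact surface can be made to cross $O(n^4)$ times, by applying to one of them a homeomorphism that fixes the boundary. Draw each triangulation close to its arcs and the boundary. The two triangulations then have a common subdivision of polynomial size. The homeomorphisms lift to the $I$-bundles and extend by the identity to $X$. This proves (1).

The curve $f$ in (2) lies on a thickened torus block, so it is parallel to a characteristic curve. Twisting along it leaves the coned triangulations of the $\Sigma$ unchanged. ∎

*Proof of Lemma 7.1.* By (1) we may assume that $X$ is atoroidal. Let $\mathcal T$ be the tree dual to the annuli. For a plane $\Pi$ covering a component of $\partial_+X$, the tree $\mathcal T_\Pi$ dual to the characteristic curves is a subtree of $\mathcal T$. Each edge of $\mathcal T$ lies in two such subtrees.

By the enclosing property of the characteristic submanifold, all lifted annuli joining two given planes are parallel into one lifted characteristic component. So distinct subtrees $\mathcal T_\Pi$ intersect in a set of diameter $O(1)$.

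**Sublemma 7.2.** *Over the groups of $\partial_+X$, we have $d\bigl(z,\sum_\Sigma z_\Sigma\bigr)=O(m)$.*

*Proof.* By Lemma 5.1, $z=\partial c$ with $|c|\le2m$, on a set whose nontrivial stabilisers are the groups of boundary tori. Place this set at vertices of $\mathcal T$, with the points of $z$ on $\Pi$ placed in $\mathcal T_\Pi$.

Put $p_\Pi(x)=x$ if $x$ is placed in $\mathcal T_\Pi$. Otherwise let $p_\Pi(x)$ be the edge by which the path from $x$ enters $\mathcal T_\Pi$, placed at its end in $\mathcal T_\Pi$. Call a simplex *concentrated* if all its points are placed at one vertex. For a triangle or tetrahedron $\sigma$, let $\Phi\sigma$ be the sum of those $p_\Pi\sigma$ that are not concentrated.

Let $u$ be the median of three points of $\sigma$. If $p_\Pi\sigma\ne0$, then $u\in\mathcal T_\Pi$. If moreover $p_\Pi\sigma$ is not concentrated, then $\mathcal T_\Pi$ contains the first edge from $u$ towards some point of $\sigma$. So $\Phi\sigma$ has at most eight terms.

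Up to concentrated triangles, $\Phi$ commutes with $\partial$. A triangle of $z$ projects to itself on its own plane, and to triangles of diameter $O(1)$ on all others. Hence $z=y+\partial\Phi c$, where $|y|=O(m)$ and the triangles of $y$ have diameter $O(1)$. By Lemma 5.2 and (1),
$$d(z,qz)\le d(z,y)+d(y,qy)+d(qy,qz)=O(m).\qquad∎$$

By (1), every block $B$ satisfies
$$\mathrm{fill}_{\pi_1B}\Bigl(\sum_{\Sigma\subset B}z_\Sigma\Bigr)\le m.\tag{2}$$

**Sublemma 7.3.** *If $\Sigma$ lies in a hyperbolic block $B$, then $d(z_\Sigma,K_\Sigma)\le\mathrm{poly}(m)$ over $\pi_1\Sigma$.*

*Proof.* The universal cover $\tilde B$ is a convex subset of $\mathbb H^3$ bounded by disjoint planes. By Lemma 5.1, the cycle in (2) bounds a chain $c$ with $|c|\le2m$, whose points we place in $\tilde B$ and at parabolic points. The points of each $z_\Sigma$ are placed on the planes over $\Sigma$ and at their cusps.

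Let $\Pi$ be a boundary plane over $\Sigma$. Let $\tilde K$ be the corresponding lift of $K_\Sigma$, with one cone point for each lifted thin component. Collapse $\Pi$ onto $\tilde K$ and take barycentric coordinates. This gives a uniformly Lipschitz map $\mu$ from $\Pi$ to probability measures on the vertices of $\tilde K$, and it extends to the cusps. Let $\pi$ be nearest point projection to $\Pi$, and put $p_\Pi=\mu\circ\pi$.

Call a simplex *short* if its diameter in the 1-skeleton of $\tilde K$ is at most $D$, where $D$ is a large constant times $g$. Let $\Phi\sigma$ be the sum over all $\Pi$ of the non-short terms of $p_\Pi\sigma$.

*The norm of $\Phi\sigma$ is $O(1)$ for triangles and tetrahedra.* The half-spaces behind the planes are disjoint. So for some absolute $\varepsilon>0$, each point is within $\varepsilon$ of at most two planes. If $\Pi$ contributes to $\Phi\sigma$, then two points $x_0,x_1$ of $\sigma$ have distant projections. Hence the geodesic $[x_0,x_1]$ stays within $\varepsilon$ of $\Pi$ along a maximal interval $I_\Pi$ of length at least 1.

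Fix a third point $x_2$ of $\sigma$, and let $o$ be its projection to $[x_0,x_1]$. Suppose $I_\Pi$ is at distance $r$ from $o$, say on the side of $x_0$. After leaving $I_\Pi$, the geodesic moves away from $\Pi$ at unit speed, up to an additive constant. So the half-space beyond $o$, perpendicular to the geodesic, has distance at least $r-O(1)$ from $\Pi$. It contains $x_1$ and $x_2$. Therefore $|p_\Pi x_1-p_\Pi x_2|=O(e^{-r})$, and since chains are alternating, $|p_\Pi\sigma|=O(e^{-r})$. Only boundedly many planes have $r$ in a given unit interval, so the sum is $O(1)$.

*Other boundary planes project to short sets.* Their projections to $\Pi$ are disjoint discs and horodiscs, as in [Ba]. Each embeds in $\Sigma$ modulo its stabiliser, with area $O(g)$. Thus a disc has radius $O(\log g)$, and a horodisc lies within $O(\log g)$ of the thin part at its cusp.

As in Sublemma 7.2, it follows that $z_\Sigma$ is within $O(m)$ of a cycle $y$ of short triangles with $|y|=O(m)$.

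*Short cycles are close to $K_\Sigma$.* The 2-complex $\tilde K$ is contractible. By the hyperbolic isoperimetric inequality, a loop of length $\ell$ in it bounds a simplicial chain of norm $O(\ell)$. Equivariantly replace edges by shortest paths, and triangles by their unique simplicial fillings. This is a chain retraction onto the simplicial chains. By coning, it moves $y$ a distance $O(Dm)$. The cycles $y$ and $K_\Sigma$ are homologous, and by Lemma 5.1 they are so on the vertex set of $\tilde K$. Hence the retraction sends $y$ to $K_\Sigma$. ∎

We can now finish the proof. For (1), sum the coned triangulations of a standard marking block by block. In a hyperbolic block the sum has a small filling by (2) and Sublemma 7.3. In an $I$-bundle the terms cancel. The remaining blocks have abelian groups.

For (2), consider an $I$-bundle. By Lemma 5.3, each $z_\Sigma$ in it is close to a triangulation. If the bundle is a product, then by (2) the triangulations at its two ends are close to each other, and we use one of them at both ends. If it is twisted, Lemma 5.5 gives a nearby triangulation lifted from the base. Use the fixed triangulations in the hyperbolic blocks, and join everything by triangulated annuli. By the two sublemmas, the resulting standard marking is within $\mathrm{poly}(m)$ of $z$. ∎

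The next section needs the following consequence.

**Corollary 7.4.** *In the setting of Lemma 7.1, let $\gamma$ be an essential simple curve in $\partial_+X$ that each edge of $z$ crosses $O(1)$ times. Then some $\mathrm{poly}(m)$-good marking contains $\gamma$.*

*Proof.* Push a copy of $\gamma$ into $X$ and drill it out. The resulting manifold $X'$ is reduced. It consists of a copy of $X$ with a thickened torus attached along an annulus around $\gamma$.

By Lemma 5.2, $z$ is within $O(m)$ of a sum of cycles over the components of $\partial_+X\setminus\gamma$. This sum can be filled inside the copy of $X$. So $\mathrm{fill}_{\pi_1X'}(z)=O(m)$. The curve $\gamma$ is characteristic in $X'$. Apply Lemma 7.1(1) to $X'$, and fill the drilled curve back in. ∎

## 8 Finding a marking through a meridian

It remains to prove Lemma 6.2. We cut the manifold along all sheets of $P$ and collapse the resulting cells at random. The count is in the spirit of Clarkson and Shor's analysis of random sampling [CS].

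*Proof of Lemma 6.2.* Assume that $P$ is normal, and replace it by two parallel copies. Let $R\ge2$ be the size of the class of $\gamma_i$. For each earlier class, attach a 2-handle along the annulus between its outermost curves. Call the result $Z$. Filling its boundary spheres gives $X_i$. Cap the curves of these classes by parallel discs to obtain a surface $\hat P$. Capped classes have at least $R$ curves, and the other classes have at most $R$.

Triangulate the quadrilaterals and the caps by diagonals, treating parallel ones alike. Then $Z$ is divided into triangular *prisms* between adjacent parallel triangles of $\hat P$, and $O(t)$ other cells of bounded complexity.

The points of $P$ on the edges of $X$ are *nodes*. A node is *singular* if it is a vertex of one of the other cells. The nodes on an edge, with the segments between them, form a *rail*. The outermost curves of each class contain singular nodes. In particular there are $O(t)$ classes.

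Glue the middle triangles of the prisms along their common sides to get a surface $E$. Its vertices correspond to rail segments. Only $O(t)$ vertices come from segments that give more than one.

*Passing to a cover.* Let $Z'$ be the union of $\hat P$, the prisms and the rails. Each component of $Z'\setminus\hat P$ is an interval bundle. It is trivial, since a Möbius band with boundary on $\hat P$ would cap off to a projective plane in $X[\Delta]$. Thus $E$ is planar. Each of its boundary curves passes next to a singular node or is parallel to an uncapped curve. Hence
$$\chi_-(E)=O(tR).\tag{3}$$

Map $Z'$ to a graph, with a vertex for each component of $\hat P$ and an edge for each component of $Z'\setminus\hat P$. Since $\hat P$ is two-sided, rails map to paths without backtracking. Pull back a finite cover of the graph whose girth exceeds the lengths of all rails. Let $n$ be its degree. In this cover of $Z'$, every rail meets every lifted component of $E$ in at most one segment.

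*A random map on the nodes.* Make the following choices independently on all rails of the cover.

- From each singular node, in each direction, *mark* all nodes up to distance $R$. Then continue marking, stopping before each further node with probability $1/R$.
- Divide the rail into *runs* of $R-1$ consecutive nodes, with a uniformly random offset.

In each run choose a *base*, lying on $\partial Z$ if possible. A run is too short to cross a capped annulus, so the interval it spans meets $\partial Z$ in a connected set.

Order the normal arcs of $P$ with those in $\partial X$ first, then by type, and then by position among the arcs of that type. Go through the arcs of the cover in this order. Keep an arc unless it would create a cycle or connect two marked nodes. Every component of $\hat P$ has a marked node, so each tree of the resulting forest contains exactly one, its *root*. Let $\varphi$ move each node along its tree to the root, and then along the rail to the base of its run.

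Every curve of $\partial P$ that lies on $\partial Z$ has a marked node. Indeed, it is outermost in its class or belongs to a class of size at most $R$. As boundary arcs come first, $\varphi$ moves the nodes of $\partial Z$ within $\partial Z$.

Represent each prism by the prism chain of Section 5. Using the paths just described, its image under $\varphi$ is a chain over $\pi_1Z$.

**Sublemma 8.1.** *The expected number of prisms of the cover with nonzero image is $O(nt)$.*

*Proof.* Call a vertex of the lifted surface $E$ *marked* if at least one end of its segment is marked. The expected number of marked vertices is $O(ntR)$. A marked vertex is *special* unless both ends are marked and lie in the same run.

By the stopping rule and the random offset, a marked vertex is special with conditional probability $O(1/R)$. Different segments in one component of $E$ lie on different rails. So this bound still holds when we condition on the whole set of marked vertices in that component.

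Build a forest in $E$ by the same rule, using the arcs parallel to normal arcs. Unmarked nodes are not singular. So around them $\hat P$ is a copy of $E$ on either side, with the same order on arcs. Pulling back the forest of $\hat P$ from either side of $E$ therefore gives the forest of $E$ for a subset of the marked vertices. Marking more vertices only removes arcs from a greedy forest. So both pulled-back forests contain the forest of $E$. Consequently the images under $\varphi$ of the two ends of a segment depend only on its root in $E$, together with the path to that root.

Call a side of a triangle of $E$ *trivial* if it lies in the forest or forms with the forest a null-homotopic loop in $E$. If the middle triangle of a prism has a trivial side, two of the three pairs coincide after applying $\varphi$. If none of its three roots is special, each pair collapses to a point. In both cases the image vanishes.

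It remains to count triangles without trivial sides. Add a collar to $E$ and remove a small neighbourhood of each tree. These triangles become disjoint hexagons, each bounded by three essential arcs. Each accounts for $-\frac12$ of Euler characteristic. So a component $E_0$ with $M$ marked vertices has at most $2(M+\chi_-(E_0))$ of them.

These triangles are determined by the set of marked vertices. Given that set, each has a special root with probability $O(1/R)$. By (3), the expected total is $O(ntR)\cdot O(1/R)$. ∎

Apply $\varphi$ to all prisms of the cover, take the expectation and divide by $n$. Add cones filling the $O(t)$ other cells. Along the $O(t)$ faces where those cells meet prisms, add the averaged prism homotopy from the identity to $\varphi$. By Sublemma 8.1, we obtain a chain $c$ over $\pi_1X_i$ with $|c|=O(t)$.

Since $\varphi$ moves boundary nodes within the boundary, $\partial c$ is the image of a cycle on $\partial Z$ homologous to the fundamental one. Let $z$ be its part on $\partial_+X_i$. This surface is incompressible, so $|z|\le4|c|$. The parts on spheres and tori can be coned off, so $\mathrm{fill}_{\pi_1X_i}(z)=O(t)$.

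Place $\gamma_i$ between the first two curves of its class. Each edge of $z$ consists of boundedly many paths, each of which follows a curve of $\partial P$, stays within a run, or stays within a face of our cell decomposition. Each such path crosses $\gamma_i$ at most twice. Corollary 7.4 now gives the required marking. ∎

Lemmas 6.1 and 6.2 are now proved, and with them Theorem 2.2 and Theorem 1.1.

## 9 Concluding remarks

Theorem 2.2 and Lemma 4.3 describe an embedding concretely. A subdivision of any embeddable complex lies in a triangulated link exterior of polynomial size, whose meridians have polynomially many bits. Layering the missing solid tori may still take exponentially many tetrahedra, because a slope with few bits can have large partial quotients.

**Question 9.1.** *Does every 2-complex that embeds in 3-space have a subdivision that is a subcomplex of a triangulated 3-sphere of polynomial size?*

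We have not tried to estimate the degrees of our polynomials. The manifolds used in [MRST] have many boundary components, which suggests a second question.

**Question 9.2.** *Is embeddability NP-hard for 3-manifolds whose boundary has bounded total genus?*
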